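\documentclass[11pt]{article}
\usepackage{amsthm,amssymb,amsfonts,amsmath}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]

\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\av}{\mathop{\mathrm{av}}\nolimits}
\newcommand{\e}{\mathbf{e}}
\newcommand{\m}{\mathfrak{m}}

\begin{document}
\title{The least singular value of Gaussian matrices\\ on expanders of bounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider $n\times n$ matrices with independent complex Gaussian entries placed on the edges of a deterministic $d$-regular bipartite expander. The degree $d$ is large but does not grow with $n$, the variances are arbitrary numbers of order one, and nothing is assumed about the girth or the local limit of the graph. We prove that the smallest singular values are of order $1/n$ and that, up to one common factor, they converge to the Bessel process of the complex Ginibre ensemble. In particular, after unfolding, the least singular value obeys Edelman's law.
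\end{abstract}

\section{Introduction}\label{s:1}
Let $H$ be an $n\times n$ matrix with independent complex Gaussian entries,
\begin{equation}\label{H}
\E H_{xy}=\E H_{xy}^2=0,\qquad \E|H_{xy}|^2=S_{xy},
\end{equation}
and let $\sigma_1\le\sigma_2\le\dots$ be its singular values. For the Ginibre ensemble, $S_{xy}=1/n$, the sequence $(n\sigma_a)_{a\ge1}$ converges in law to $(\beta_a)_{a\ge1}$, where $\beta_1^2<\beta_2^2<\dots$ form the determinantal process on $(0,\infty)$ with the Bessel kernel
\begin{equation}\label{Bes}
\mathcal K(\xi,\eta)=\int_0^1J_0(2\sqrt{s\xi})J_0(2\sqrt{s\eta})\,ds,
\end{equation}
and $\p(\beta_1\ge t)=e^{-t^2}$ (see \cite{Ed:88}, \cite{F:93}).

Much is known about the effect of a non-zero mean. The bound of Sankar, Spielman and Teng \cite{SST:06} holds for every deformation. Near the spectral edge it was sharpened by Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES:20} for scalar shifts, and by M.~Shcherbina and T.~Shcherbina \cite{SS:22} for general deformations. The order of $\E\sigma_1$ for an arbitrarily deformed real Ginibre matrix was found in \cite{HSW:26}. The limiting law itself is known to be universal for i.i.d.\ entries \cite{TV:10} and for sparse matrices with polynomially many randomly placed entries per row \cite{CL:19}.

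All these ensembles are of mean field type. The same laws are expected whenever the states of the matrix are delocalized, even if every row contains a bounded number of entries at prescribed places. For prescribed variance profiles, however, the results of \cite{RZ:16}, \cite{C:18}, \cite{T:23} are lower bounds on $\sigma_1$, and the sparse case is described as poorly understood in the survey \cite{T:22}. Even the circular law for doubly stochastic profiles of slowly growing degree is very recent \cite{HS:26}. Local universality has been proved for adjacency matrices of random regular graphs, including those of fixed degree (see \cite{HMY:24}, \cite{HHW:26}, \cite{OAI:26}), but there the graph is itself random and locally a tree.

Here we prove universality of the smallest singular values for a deterministic pattern of fixed degree. Write $x\sim y$ if $S_{xy}\ne0$. This defines a bipartite graph on the rows $x$ and the columns $y$, with edge set $\mathcal E$ and $n\times n$ adjacency matrix $\mathcal A$. The graph and the variances may depend on $n$ in any way, subject to the following conditions with fixed $d$, $\alpha>0$ and $S_*\ge1$.

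\medskip
\textit{Assumptions (A1)--(A3)}:
\begin{enumerate}
\item[(A1)] The graph is $d$-regular, and $1\le S_{xy}\le S_*$ for $x\sim y$.
\item[(A2)] The second largest singular value of $\mathcal A$ is at most $\lambda d$, where $\lambda=d^{-\alpha}$.
\item[(A3)] $d\ge d_0$, where $d_0=d_0(\alpha,S_*)$ is a sufficiently large constant.
\end{enumerate}
For large degree, (A2) holds with a fixed $\alpha$ in the following examples:
\begin{enumerate}
\item[(1)] bipartite Ramanujan graphs, such as the Cayley graphs of \cite{LPS:88};
\item[(2)] block matrices, in which every edge of a Ramanujan graph of degree $d'$ carries a full $W\times W$ block, $W\le d'$;
\item[(3)] the edge-disjoint union of a Ramanujan graph of degree $d'$ and any regular bipartite graph of degree at most $\sqrt{d'}$, for instance a band.
\end{enumerate}
Some expansion is necessary: for a direct sum of $d\times d$ Ginibre blocks the smallest singular values are of order $n^{-1/2}$ and have Poisson statistics.

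For non-negative random variables we write $\xi\lesssim\eta$ if
\begin{equation}\label{lesssim}
\lim_{C\to\infty}\limsup_{n\to\infty}\p(\xi>C\eta)=0,
\end{equation}
and $\xi\asymp\eta$ if also $\eta\lesssim\xi$. Such a bound is \textit{uniform in $k$} if (\ref{lesssim}) holds with $\sup_k$ in front of $\limsup_n$. The symbol $o(1)$ means convergence to zero in probability. A quantity depending on $n$ and $K$ is \textit{negligible} if it tends to zero in probability as first $n\to\infty$ and then $K\to\infty$.

Our first result identifies the scale.
\begin{theorem}\label{t:1}
Assume (A1)--(A3). Then $n\sigma_a\asymp1$ for every fixed $a$, and $\sum_{a>K}(n\sigma_a)^{-2}$ is negligible.
\end{theorem}
The second one describes the unit singular vectors $r_a,l_a$, $Hr_a=\sigma_al_a$. They are Gaussian up to local amplitudes, which are common to all the vectors.
\begin{theorem}\label{t:2}
Assume (A1)--(A3), and let $(x,y)$ be a uniformly chosen edge. Every limit in law of $(\sqrt n\,l_a(x),\sqrt n\,r_a(y))_{a\ge1}$ has the form $(\tilde s\tilde z_a,sz_a)_{a\ge1}$. Here $\tilde z_a,z_a$ are i.i.d.\ standard complex Gaussians independent of $(\tilde s,s)$, the amplitudes $\tilde s,s$ are positive, and $\E\tilde s^2=\E s^2=1$.
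\end{theorem}
The main result is
\begin{theorem}\label{t:3}
Assume (A1)--(A3). Then for every $k$
\begin{equation}\label{main}
\Big(\frac{\sigma_2}{\sigma_1},\dots,\frac{\sigma_k}{\sigma_1}\Big)\Longrightarrow
\Big(\frac{\beta_2}{\beta_1},\dots,\frac{\beta_k}{\beta_1}\Big),\qquad n\to\infty.
\end{equation}
Moreover, every limit in law of $(n\sigma_a)_{a\ge1}$ has the form $(\beta_a/\varrho)_{a\ge1}$, where $\varrho\in(0,\infty)$ is independent of $(\beta_a)$.
\end{theorem}
The number of $\beta_a\le R$ has mean $(2/\pi+o(1))R$, and its variance does not exceed its mean. Hence $\beta_k/k\to\pi/2$ a.s., and (\ref{main}) gives Edelman's law in units of the local level spacing.
\begin{theorem}\label{t:4}
Assume (A1)--(A3). Then for every $t\ge0$
\[
\lim_{k\to\infty}\limsup_{n\to\infty}\Big|\p\Big(\frac{\pi k}{2\sigma_k}\,\sigma_1\ge t\Big)-e^{-t^2}\Big|=0.
\]
\end{theorem}
The factor $\varrho$ plays the role of the density of states at zero. We do not compute it, and we do not prove that it is non-random. The proof uses that the entries are complex, centred and Gaussian.

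At fixed degree the resolvent entries do not concentrate, and we have no self-consistent equation for them, so we work without a local law. First, expansion gives a moment bound for null vectors of submatrices of $H$. Next, we resample one row at a time in a way that preserves a chosen vector, and show that such moves scramble all the other low singular vectors. This forces their coordinates to be spherically distributed; the last implication is in the spirit of \cite{Ea:86}. Finally, we resample $m$ entries of $H$. The corresponding $m$ columns of the new inverse are then described, as $n\to\infty$, by an $m\times m$ deformed Ginibre matrix, and for large $m$ they determine the smallest singular values. The idea of sampling the inverse is due to Tao and Vu \cite{TV:10}.

Section 2 contains the estimate for null vectors. Theorems \ref{t:1}, \ref{t:2} and \ref{t:3} are proved in Sections 3, 4 and 5. The Appendix collects what we need about the deformed Ginibre ensemble.

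\section{Representation of the null vectors}\label{s:2}
A regular bipartite graph has a perfect matching, so $G=H^{-1}$ exists a.s. We denote by $h_x$ the rows of $H$, by $\e_x$ the coordinate vectors, by $\av$ the average over rows, columns or edges, and by $\|\cdot\|_2$ the Hilbert--Schmidt norm. Let $x_1,x_2,\dots$ be independent uniform rows, independent of $H$. Set
\[
V_k=\mathrm{span}\{G\e_{x_1},\dots,G\e_{x_k}\}=\{\varphi:\ h_x\varphi=0\ \text{for}\ x\ne x_1,\dots,x_k\},
\]
and let $P_k$ be the orthogonal projection on $V_k$. Constants $c,C$ never depend on $n$ or $k$. Since $H^*$ also satisfies (A1)--(A3), every statement below has a version with rows and columns exchanged.

\begin{proposition}\label{p:null}
Let $\psi$ be either
\begin{enumerate}
\item[(a)] a uniformly distributed unit vector of $V_k$, $k\ge1$, or
\item[(b)] $Gw/\|Gw\|$, where $w$ is an independent standard Gaussian vector.
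\end{enumerate}
In case (a) let $\Omega$ be the event that no two of $x_1,\dots,x_k$ have a common neighbour, so that $\p(\Omega)\to1$. In case (b) let $\Omega$ be the sure event. There is $p>1$ such that
\begin{equation}\label{mom}
\E\{1_\Omega\av_y(n|\psi_y|^2)^p\}\le C.
\end{equation}
In case (a) we also have $n|\psi_y|^2\gtrsim1$ for an independent uniform $y$, uniformly in $k$.
\end{proposition}

We start from a representation of null vectors. It compares the Kac--Rice formula in logarithmic coordinates (cf.\ \cite{MR:04}) with the spanning tree description of the dual variables of an assignment problem (cf.\ \cite{Mo:26}, \cite{CSS:26}). We claim no novelty for it.

\begin{lemma}\label{l:rep}
Let $M$ be an $(n-1)\times n$ matrix with independent centred complex Gaussian entries of arbitrary variances $S_{xy}\ge0$, whose maximal minors are a.s.\ non-zero. Let $M\psi=0$, $\psi_n=1$, and let $E_{xy}$ be i.i.d.\ standard exponential variables. Then there are a vector $T=T(E)$ distributed as $(|\psi_y|^2)_y$ and an injection $\m$ from rows to columns such that
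\begin{equation}\label{dual}
S_{x\m(x)}T_{\m(x)}/E_{x\m(x)}=\max_yS_{xy}T_y/E_{xy}\quad\text{for all }x.
\end{equation}
\end{lemma}
\textit{Proof.} For a positive vector $T$ put $Z_x=\sum_yS_{xy}T_y$ and $p_{xy}=S_{xy}T_y/Z_x$. A \textit{tree} $\mathfrak t$ assigns to each row $x$ a pair of columns $\{y_x,y_x'\}$ with positive variances, so that these pairs form a spanning tree on the columns.

Write $\psi_y=e^{z_y}$, $T_y=|\psi_y|^2$, and apply the Kac--Rice formula to the equation $M\psi=0$. The density of $M\psi$ at zero is $\prod_x(\pi Z_x)^{-1}$, and the Jacobian is $|\det(M_{xy}\psi_y)_{y<n}|^2$. Given $M\psi=0$, the rows $(M_{xy}\psi_y)_y$ are independent and centred, with covariances
\[
Z_x\sum_{y<y'}p_{xy}p_{xy'}(\e_y-\e_{y'})(\e_y-\e_{y'})^*.
\]
Expand the determinant by multilinearity. A reduced incidence matrix has determinant $\pm1$ for a spanning tree and $0$ otherwise. Integrating out the phases, we find that $(\log T_y)_{y<n}$ has the density
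\begin{equation}\label{tree}
\sum_{\mathfrak t}\prod_xp_{xy_x}p_{xy_x'}.
\end{equation}

Now, given $E$ and $\mathfrak t$, there is a unique $T^{\mathfrak t}$ with $T^{\mathfrak t}_n=1$ for which $S_{xy}T^{\mathfrak t}_y/E_{xy}$ takes the same value $U_x$ at $y=y_x$ and $y=y'_x$, for every $x$. Call $\mathfrak t$ feasible if each $U_x$ is the maximum in its row. The rows are independent, and
\[
\int_0^\infty p_{xy}p_{xy'}\,ue^{-u}du=p_{xy}p_{xy'}.
\]
Hence the density of $\log T^{\mathfrak t}$ on the event of feasibility is the $\mathfrak t$-term of (\ref{tree}). In particular, the mean number of feasible trees is one.

Rooting a feasible tree at $y$ gives a bijection from the rows to the columns other than $y$ which satisfies (\ref{dual}). It maximizes $\prod_xS_{x\m(x)}/E_{x\m(x)}$ among such bijections, and the maximum equals $T^{\mathfrak t}_y\prod_xU_x/\prod_{y'}T^{\mathfrak t}_{y'}$. So all feasible trees have the same $T^{\mathfrak t}$. This vector a.s.\ determines the tree, since a third maximizer in a row has probability zero. Thus there is a.s.\ exactly one feasible tree, and we take $T=T^{\mathfrak t}$. $\square$

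\medskip
\noindent{\it Proof of Proposition \ref{p:null}}

In case (a) fix $x_1,\dots,x_k$ in $\Omega$, and let $M$ be obtained from $H$ by deleting these rows and adding $k-1$ standard Gaussian rows. In case (b) let $M=(H,-w)$. The maximal minors are non-zero by Hall's theorem, because in a connected regular bipartite graph every proper non-empty set of rows has more neighbours than elements.

Apply Lemma \ref{l:rep}. Let $I$ consist of the deleted rows in case (a), and of the row matched to the extra column, if there is one, in case (b). Each column of $H$ has at most one neighbour in $I$. For $x\notin I$ and $y\sim x$ we have $\m(x)\sim x$ and
\begin{equation}\label{key}
T_{\m(x)}\ge T_y/q_{xy},\qquad q_{xy}:=\frac{E_{xy}/S_{xy}}{\min_{y'\sim x}E_{xy'}/S_{xy'}}.
\end{equation}
From now on $y$ runs over the columns of $H$. We show that (\ref{key}) forces the level sets of $T$ to grow quickly as the level is lowered.

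Call two columns adjacent if they share a row. There are at most $(ed^2)^j$ connected sets of size $j$ containing a given column. If $f$ is supported on at most $\lambda^2n$ columns, then by (A2)
\begin{equation}\label{exp}
\|\mathcal Af\|^2\le2\lambda^2d^2\|f\|^2.
\end{equation}
In particular, a set $B$ of at most $\lambda^2n$ columns has at least $N|B|$ neighbouring rows, where $N=\lfloor1/(2\lambda^2)\rfloor$.

\textit{Step 1: bad sets are rare.} Put $\ell=\lceil32S_*\rceil$ and $D=\lambda^{-1/\ell}$. Let $B$ be connected, $|B|\le\lambda^2n$, and let $f:B\to\{D,D^2,\dots,D^\ell\}$. Say that $f$ \textit{hits} the row $x$ if $q_{xy}\le f_y$ for some neighbour $y\in B$. These events are independent for different $x$. A hit occurs if the minimum of $E_{xy}/(S_{xy}f_y)$ over the neighbours in $B$ is smaller than the minimum of $E_{xy}/S_{xy}$ over the other neighbours. So, by (\ref{exp}) and $f\le1/\lambda$, the mean number of hits is at least
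\[
\sum_x\frac{(\mathcal Af)_x}{(\mathcal Af)_x+S_*d}\ge\frac{\|f\|_1}{S_*}-\frac{2\lambda^2\|f\|^2}{S_*^2}\ge\frac{\|f\|_1}{2S_*}.
\]
Call $B$ \textit{bad} if some $f$ hits fewer than $\|f\|_1/(4S_*)$ rows. By the Chernoff bound this has probability at most $\ell^{|B|}e^{-D|B|/(16S_*)}$. Let $b_y$ be the maximal size of a bad set containing $y$, or $0$ if there is none. As $D$ is a fixed power of $d$, for large $d$
\begin{equation}\label{by}
\p(b_y\ge j)\le e^{-j}.
\end{equation}

\textit{Step 2: growth of large components.} Call a connected set $B$ \textit{large} if $|B|>b_y$ for some $y\in B$. A large set is not bad, and its connected supersets are large. For $j\in\mathbb Z$ let $\mathcal L_j$ be the union of the large components of $\{y:T_y\ge D^j\}$. These sets decrease in $j$. Let $j_*$ be the last $j$ with $|\mathcal L_j|>\lambda^2n$.

For $j\ge j_*$ define $f$ on $\mathcal L_{j+1}$ by $f_y=D^i$, where $i\le\ell$ is maximal with $y\in\mathcal L_{j+i}$. Different components of $\mathcal L_{j+1}$ have disjoint sets of neighbours, and a component $B$ has at most $|B|$ neighbours in $I$. Since $D\ge8S_*$, the function $f$ hits at least $\|f\|_1/(8S_*)$ rows outside $I$. By (\ref{key}), $\m$ maps these rows into $\mathcal L_j$. Therefore
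\[
|\mathcal L_j|\ge\frac1{16S_*}\sum_{i=1}^\ell D^i|\mathcal L_{j+i}|\ge\frac2\ell\sum_{i=1}^\ell D^i|\mathcal L_{j+i}|,\qquad j\ge j_*.
\]
Define $\kappa>1$ by $D^{\ell(\kappa-1)}=3/2$, and let $\Sigma=\sum_{j\ge j_*}D^{\kappa(j-j_*)}|\mathcal L_j|$, which is a finite sum. Summing the last inequality with these weights gives $\Sigma\ge\frac43(\Sigma-Cn)$, so $\Sigma\le Cn$. Since $\av T\ge\lambda^2D^{j_*}$, the vector $\tilde T_y=\max\{D^j:y\in\mathcal L_j\}$ satisfies
\begin{equation}\label{Tk}
\av\tilde T^\kappa\le C(\av T)^\kappa.
\end{equation}

\textit{Step 3: comparison of $T$ and $\tilde T$.} The variables $q_x=\max_{y\sim x}q_{xy}$ are independent, and $\p(q_x>R)\le S_*d^2/R$. Fix $y$. For $j\le\lambda^2n$ let $R_j$ be the least $R$ such that every connected $B\ni y$ of size $j$ has at least $3j$ neighbours with $q_x\le R$. For $R\ge d^{10}$ and large $d$,
\[
\p(R_j>R)\le(ed^2)^j2^{Nj}(S_*d^2/R)^{(N-3)j}\le R^{-Nj/2}.
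\]
Hence $Z=\max_jj\log_+(R_j/d^{10})$ satisfies $\p(Z>z)\le e^{-Nz/2}$.

If $T\ge\tau$ on a connected set $B\ni y$ of size $j$, then (\ref{key}) gives $T\ge\tau/R_j$ on a connected superset of size $2j$. Start from $\{y\}$ and double until the size exceeds $b_y$. We obtain
\[
T_y\le D\Lambda_y\tilde T_y,\qquad \Lambda_y:=\prod_{i\ge0:\ 2^i\le b_y}R_{2^i}\le(2b_y+1)^{10\log_2d}e^{2Z},
\]
and $\E\Lambda_y^{N/16}\le C$ by (\ref{by}). Put $1/p=1/\kappa+16/N$. Then $p>1$ for large $d$, because $\kappa-1=\log(3/2)/(\alpha\log d)$ while $N$ is of order $d^{2\alpha}$. H\"older's inequality and (\ref{Tk}) give (\ref{mom}).

\textit{Step 4: the lower bound.} Fix $\eta>0$. By (\ref{mom}) and the Paley--Zygmund inequality, with probability at least $1-\eta$ the set $B_0=\{T\ge\frac12\av T\}$ has at least $cn$ elements. By (A2), a set $B$ with $cn\le|B|\le(1-\eta)n$ has at least $|B|+c'n$ neighbours. Choose $R$ such that, with probability tending to one, fewer than $c'n/2$ rows have $q_x>R$ or lie in $I$. By (\ref{key}), the sets $B_i=\{T\ge\frac12R^{-i}\av T\}$ then gain $c'n/2$ elements at each step until their size exceeds $(1-\eta)n$. None of the constants depends on $k$. $\square$

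\section{Proof of Theorem \ref{t:1}}\label{s:3}
We repeatedly use two standard bounds for $Q=\sum a_j|z_j|^2$, where $a_j\ge0$ and $z_j$ are independent standard complex Gaussians:
\begin{equation}\label{Q}
\p(Q\le\tau\E Q)\le e\tau,\qquad\p(Q\ge\E Q/2)\ge1/8.
\end{equation}
Put $|\varphi|_x^2=\sum_yS_{xy}|\varphi_y|^2$. In case (a) of Proposition \ref{p:null} the conditional mean of $|\psi_y|^2$ is $P_k(y,y)/k$. Hence, for a uniform $y$ and uniformly in $k$,
\begin{equation}\label{Pk}
\E\{1_\Omega(nP_k(y,y)/k)^p\}\le C,\qquad P_k(y,y)\gtrsim k/n.
\end{equation}

Let $\delta_k$ be the norm of the functional $h_{x_{k+1}}$ on $V_{k+1}$. Here and below we ignore the event that two of the sampled indices coincide, whose probability tends to zero. Then
\begin{equation}\label{dk}
\|(1-P_k)G\e_{x_{k+1}}\|=1/\delta_k.
\end{equation}
The row $x_{k+1}$ is not a typical site for $V_{k+1}$, so (\ref{Pk}) does not apply there directly. We use a resonance argument, in the spirit of \cite{AW:13}.

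\begin{lemma}\label{l:dist}
We have $\delta_k^2\asymp(k+1)/n$, uniformly in $k\ge0$.
\end{lemma}
\textit{Proof.} Let $k\ge1$ and $x=x_{k+1}$. Let $a_0\ge a_1\ge\dots$ be the eigenvalues of the form $|\cdot|_x^2$ on $V_{k+1}$; they do not depend on $h_x$. In the eigenbasis $h_x$ has independent coordinates $\sqrt{a_j}z_j$. Put $b=\sum_{j\ge1}a_j$ and $Q=\sum_{j\ge1}a_j|z_j|^2$, so that $\delta_k^2=a_0|z_0|^2+Q$. Since $V_k=V_{k+1}\cap\ker h_x$, the trace of the form on $V_k$ is
\[
t:=\sum_yS_{xy}P_k(y,y)=\sum_ja_j\big(1-a_j|z_j|^2/\delta_k^2\big).
\]
Consequently
\[
b\le t\le b+Q/|z_0|^2,\qquad t\ge a_0Q/\delta_k^2.
\]
The first pair of inequalities and (\ref{Pk}) give $b\asymp k/n$. Given the other rows, the event $\{a_0|z_0|^2\le b/2\le Q\}$ has probability at least $c\min(1,b/a_0)$, and on it $t\ge a_0/2$. So the conditional mean of $t^p$ is at least $ca_0^{p-1}\min(a_0,b)$. As $p>1$, (\ref{Pk}) implies $a_0\lesssim k/n$. Now (\ref{Q}) gives $\delta_k^2\asymp a_0+b\asymp k/n$.

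For $k=1$ we have shown that both eigenvalues of $|\cdot|^2_{x_2}$ on $V_2$ are $\asymp1/n$. By symmetry the same holds for $|\cdot|^2_{x_1}$. Since $V_1\subset V_2$, this settles the case $k=0$. $\square$

\medskip
Put $\gamma_x=n\|G\e_x\|^2/\|G\|_2^2$. Given $H$, with probability at least $1/5$ a standard Gaussian $w$ satisfies both $|(G^*w)_x|\ge\|G\e_x\|$ and $\|G^*w\|^2\le10\|G\|_2^2$. Thus case (b) of Proposition \ref{p:null} for $H^*$ gives
\begin{equation}\label{gam}
\E\av\gamma^p\le C.
\end{equation}
Since $\av\gamma=1$, the fraction of rows with $\gamma_x\ge1/2$ is $\gtrsim1$. For a uniform $x$ we have $\|G\e_x\|^2\asymp n$ by Lemma \ref{l:dist}. Together these facts give $\|G\|_2\asymp n$, and so $n\sigma_1\gtrsim1$.

Next, since $P_KG$ has rank at most $K$,
\begin{equation}\label{tail}
\sum_{a>K}(n\sigma_a)^{-2}\le n^{-2}\|(1-P_K)G\|_2^2=\av_xn^{-1}\|(1-P_K)G\e_x\|^2.
\end{equation}
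For a uniform $x$ the averaged quantity is $\lesssim1/K$ uniformly in $K$. It is also at most $\gamma_x\|G\|_2^2/n^2$. By (\ref{gam}), the right hand side of (\ref{tail}) is negligible.

Finally, the Gram determinant of $G\e_{x_1},\dots,G\e_{x_j}$ equals $\prod_{k<j}\delta_k^{-2}\asymp n^j$. By the Cauchy--Binet formula its mean given $H$ is at most $j!\,n^{-j}\|G\|_2^{2(j-1)}\sum_{a\ge j}\sigma_a^{-2}$. Hence $\sum_{a\ge j}(n\sigma_a)^{-2}\gtrsim1$. The terms with $a>K$ are negligible, so $n\sigma_j\lesssim1$. $\square$

\section{Proof of Theorem \ref{t:2}}\label{s:4}
Let $\Pi_K^r$ and $\Pi_K^l$ be the projections on the spans of $r_1,\dots,r_K$ and of $l_1,\dots,l_K$. A random vector $\varphi$ is \textit{low} if $\|\varphi\|\lesssim1$ and $\|(1-\Pi^r_K)\varphi\|$ is negligible. \textit{Left low} vectors are defined with $\Pi^l_K$. The previous section gives two facts.
\begin{enumerate}
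\item[(L1)] Every vector of $V_k$ of norm $\lesssim1$ is low. Indeed, the vectors $n^{-1/2}G\e_{x_i}$ are low, and their Gram matrix has eigenvalues $\asymp1$.
\item[(L2)] If $\varphi$ is low, then $\|(1-P_K)\varphi\|$ is negligible. This follows from (\ref{tail}) and $r_a=\sigma_aGl_a$.
\end{enumerate}
A random vector $v$ with $\|v\|\le1$ is \textit{flat} if its modulus
\[
M\mapsto\limsup_{n\to\infty}\E\sum_y|v_y|^21\{n|v_y|^2>M\}
\]
tends to zero as $M\to\infty$.

\subsection{Resampling a row}
Fix $K\ge3$. Choose $K$ uniform rows, independently of $H$ and of the $x_i$, and let $V$ be the corresponding copy of $V_K$. Let $w$ be a standard Gaussian vector supported on these rows, and set $\psi=Gw/\|Gw\|$. Given $H$ and the rows, $\psi$ has a density on the unit sphere of $V$ whose maximum and minimum are $\asymp1$, by (L1). So $\psi$ is flat and $n|\psi_y|^2\gtrsim1$, by Proposition \ref{p:null}.

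Take an independent uniform row $x$. The plane $\mathcal W=\mathrm{span}\{Gw,G\e_x\}$ is determined by $w$ and the rows other than $h_x$. Given these, decompose the Gaussian vector $h_x=h^\parallel+h^\perp$, where $h^\parallel$ is its conditional mean given its restriction to $\mathcal W$. Replace $h^\perp$ by an independent copy. Call the new matrix $H'$, and mark by a prime all quantities computed from it. Given $x$ and $w$, the pair $(H,H')$ is exchangeable, and
\[
\psi'=\psi.
\]
Put $\Delta_x(u)=\min_{\zeta\in\mathbb C}|u-\zeta\psi|_x$. If $u$ is chosen independently of the new copy of $h^\perp$, then
\begin{equation}\label{kick}
|h_x'u|\gtrsim\Delta_x(u)
\end{equation}
with constants not depending on $u$. To see this, write $u=\zeta\psi+u_1+u_2$, where the terms are orthogonal for $|\cdot|_x$, $u_1\in\mathcal W$, and $u_2$ is orthogonal to $\mathcal W$. The form $|\cdot|_x$ is a.s.\ non-degenerate on $\mathcal W$, because $h_x\psi=0$ and $h_xG\e_x=1$. So $|h^\parallel u|$ equals $|u_1|_x$ times the norm of a standard Gaussian vector in $\mathbb C^2$. The new part of the row adds an independent Gaussian of variance $|u_2|_x^2$.

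We allow all objects to depend on auxiliary randomness, which is independent of $H$, $w$ and the $x_i$ and is not resampled. A vector $v=v(H,w)$ is \textit{stable} if $\|v-v'\|=o(1)$. A \textit{mark} is a family $\theta_e(H)$, $e\in\mathcal E$, with $|\theta_e|\le1$, such that $\av_e|\theta_e-\theta'_e|=o(1)$ for every $K$, both for the resampling above and for its analogue for columns. For a mark $\theta$ set
\begin{equation}\label{chi}
\chi(l,\varphi)=\av_{(x,y)\in\mathcal E}\ \theta_{xy}\exp\{i\sqrt n\,\Re(l_x+\varphi_y)\}.
\end{equation}
This function and its gradient are Lipschitz, uniformly in $n$. Our aim is
\begin{proposition}\label{p:iso}
If $l,\tilde l$ are left low, $\varphi,\tilde\varphi$ are low, $\|l\|=\|\tilde l\|$ and $\|\varphi\|=\|\tilde\varphi\|$, then $\chi(l,\varphi)-\chi(\tilde l,\tilde\varphi)=o(1)$.
\end{proposition}

\subsection{Right singular vectors}
\begin{lemma}\label{l:P}
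Let $v\perp\psi$ be flat and $\eta>0$. There is $c>0$, depending on $v$ only through a bound on its modulus, such that the following holds for large $n$ with probability at least $1-\eta/2$. Every $u$ with $\|u\|\le1$ and $|(v,u)|\ge\eta$ satisfies $\Delta_x(u)\ge cn^{-1/2}$ for at least $cn$ rows $x$.
\end{lemma}
\textit{Proof.} Put $\zeta_y=u_y/\psi_y$. We choose constants $Z,\gamma,\gamma',\tau$ in this order, with $\gamma'$ as small as we wish, so that outside an event of probability $\eta/2$:
\begin{itemize}
\item for every $u$ in the unit ball, $|\zeta_y|\le Z$ for half of the columns;
\item $\|v1_B\|<\eta/(2+2Z)$ whenever $|B|\le\gamma n$;
\item $n|\psi_y|^2\ge\tau$ for all but $\gamma'n$ columns.
\end{itemize}
Suppose that the conclusion fails for some $u$. Then for all but $(c+d\gamma')n$ rows $x$, the oscillation of $\zeta$ on the neighbours of $x$ is at most $2c/\sqrt\tau$. Let $F$ be the stereographic projection of $\mathbb C$ to the unit sphere. By (A2),
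\[
(1-\lambda^2)\av_{y,y'}|F(\zeta_y)-F(\zeta_{y'})|^2\le\av_x\av_{y,y'\sim x}|F(\zeta_y)-F(\zeta_{y'})|^2\le C(c+d\gamma'+c^2/\tau).
\]
If $\gamma'$ and then $c$ are small enough, there is therefore $\zeta_0$ with $|\zeta_0|\le Z$ such that $|\zeta_y-\zeta_0|\le\eta/2$ outside a set $B$ of size at most $\gamma n$. But then
\[
|(v,u)|=|(v,u-\zeta_0\psi)|\le\eta/2+(1+Z)\|v1_B\|<\eta.\qquad\square
\]

\begin{lemma}\label{l:R}
If $v\perp\psi$ is flat and stable, then $(v,\varphi)=o(1)$ for every low $\varphi$.
\end{lemma}
\textit{Proof.} By (L2) it suffices to show that $m_k=\E\|P_kv\|^2\to0$ for every $k$. Suppose that $m_{k_0}\ge2\eta$ along a subsequence. For $k\ge k_0$ put $u=P_kv$; then $(v,u)=\|u\|^2\ge\eta$ with probability at least $\eta$. Resample the row $x=x_{k+1}$. By Lemma \ref{l:P} and (\ref{kick}), $|h_x'u|\ge cn^{-1/2}$ with probability at least $c$.

On the other hand, $V_{k+1}'=V_{k+1}$, and $h'_x$ vanishes on $V_k'$. Hence
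\[
|h'_xu|=|h_x'(P_k-P_k')v|\le\delta_k'\Big(\|(P_{k+1}-P_k)v\|+\|(P'_{k+1}-P'_k)v'\|+\|v-v'\|\Big).
\]
Each of the first two norms has second moment $m_{k+1}-m_k$. By Lemma \ref{l:dist}, $\delta_k'\lesssim\sqrt{k/n}$ uniformly in $k$. Thus $\liminf_n(m_{k+1}-m_k)\ge c/k$ for all $k\ge k_0$. This contradicts $m_k\le1$. $\square$

\begin{lemma}\label{l:iso}
If $\varphi,\tilde\varphi$ are low and have equal norms, then $\chi(0,\varphi)-\chi(0,\tilde\varphi)=o(1)$.
\end{lemma}
\textit{Proof.} Fix $t\ge0$. The derivative of $\chi(0,\cdot)$ at $t\psi$ in the direction $\varphi$ is $i\sum_yv_y\Re\varphi_y$, where
\[
v_y=n^{-1/2}e^{it\sqrt n\Re\psi_y}\av_{x\sim y}\theta_{xy}.
\]
The projections of $v$ and $\bar v$ on $\psi^\perp$ are flat and stable. By Lemma \ref{l:R} and (L1), the maximal modulus of this derivative over unit $\varphi\in V$, $\varphi\perp\psi$, is $o(1)$. This maximum is a Lipschitz function of $\psi$, and the density of $\psi$ is $\gtrsim1$. So it is $o(1)$ uniformly on the unit sphere of $V$.

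Since $K\ge3$, any two unit vectors of $V$ are joined by two quarter circles through a vector orthogonal to both. Along these arcs the velocity is orthogonal to the position in the Hermitian sense. Hence $\chi(0,\cdot)$ is constant up to $o(1)$ on the sphere of radius $t$ in $V$. By the Lipschitz property this holds uniformly for bounded $t$. It remains to let $K\to\infty$ and use (L2). $\square$

\medskip
Take $\theta=1$. Then the coordinates of every low unit vector $\varphi$ have asymptotically the same empirical distribution, after multiplication by $\sqrt n$, as those of a unit vector of $V_1$. Both distributions have second moment one. Therefore Proposition \ref{p:null} gives
\begin{equation}\label{flat}
\varphi\ \text{is flat, and}\quad n|\varphi_y|^2\gtrsim1\ \text{for an independent uniform }y,
\end{equation}
with a modulus and constants which do not depend on $\varphi$. The same is true for left low unit vectors.

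\subsection{Left singular vectors}
The next lemma shows that resampling rows also scrambles the left singular vectors.
\begin{lemma}\label{l:L}
If $v$ is stable and $\|v\|\le1$, then $(v,l)=o(1)$ for every left low $l$.
\end{lemma}
\textit{Proof.} Let $y_1,y_2,\dots$ be independent uniform columns, and let $Y$ be $H$ without the columns $y_1,\dots,y_k$. The projection $Q_k$ on $\ker Y^*$ is the analogue of $P_k$ for $H^*$. Put
\[
Y^+=(Y^*Y)^{-1}Y^*,\qquad u=Y^+v,\qquad\rho=v-Yu=Q_kv,\qquad m_k=\E\|\rho\|^2.
\]
Vectors are extended by zero to the deleted columns, so that $Y^+=G(1-Q_k)$. We must prove that $m_k\to0$. Suppose that $m_{k_0}\ge2\eta$ along a subsequence.

Deleting one more column $y$ increases $\|\rho\|^2$ by $|u_y|^2$ times the squared distance from this column to the span of the other columns of $Y$. By Lemma \ref{l:dist} for $H^*$, this squared distance is $\asymp k/n$ uniformly in $k$. We will show that for every large $k$, large $n$ and a uniform $y$,
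\begin{equation}\label{goal}
\p\big(|u_y|\ge c\sqrt n/k\big)\ge c.
\end{equation}
Then $\liminf_n(m_{k+1}-m_k)\ge c/k$, which is again impossible.

Resample a uniform row $x$, and put $\hat u=(Y')^+v$, $\hat\rho=v-Y'\hat u$. The equations $Y^*\rho=0$ and $(Y')^*\hat\rho=0$ give, on the remaining columns,
\[
Y^*Y(\hat u-u)=(h_x')^*\hat\rho_x+h_x^*(h_x\hat u-v_x).
\]
Therefore
\begin{equation}\label{id}
h'_x(\hat u-u)=\|h_x'Y^+\|^2\hat\rho_x+(h_x'Y^+\e_x)(h_x\hat u-v_x).
\end{equation}
We estimate three of the factors on the right, uniformly in $k$.

First, fix $y\sim x$ and regard $\det Y^*Y$ as a function of $\xi=H_{xy}$. By the Cauchy--Binet formula it has the form $a|\xi-\xi_0|^2+b$ with $a,b\ge0$. Its logarithmic derivative in $\xi$ is $Y^+_{yx}$. As in \cite{AM:93}, this gives
\begin{equation}\label{AM}
|Y^+_{yx}|\le|H_{xy}-\xi_0|^{-1}\lesssim1,\qquad\text{and so}\quad|h'_xY^+\e_x|\lesssim1.
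\end{equation}

Second, let $\varphi=Y^+z$, where $z$ is an independent standard Gaussian vector. The norms of the rows of $Y^+$ are the reciprocals of the distances considered above, so $\|\varphi\|^2\gtrsim\|Y^+\|_2^2\gtrsim n^2/k$. As $\varphi$ does not depend on $w$, its component $\varphi^\perp$ orthogonal to $\psi$ has norm $\gtrsim\|\varphi\|$. The vector $\varphi/n$ is low by Theorem \ref{t:1}, and hence so is $\varphi^\perp/\|\varphi^\perp\|$. By (\ref{flat}), Lemma \ref{l:P} applies to this unit vector, in the roles of both $u$ and $v$, with constants independent of $k$. Recall that $\p(\|\rho\|^2\ge\eta)\ge\eta$. Using also (\ref{kick}) and $|h_x'\varphi|\lesssim\|h_x'Y^+\|$, we find that with probability at least $c$
\begin{equation}\label{ev}
\|\rho\|^2\ge\eta\quad\text{and}\quad\|h_x'Y^+\|^2\ge cn/k.
\end{equation}

Third, $\ker Y^*$ and $\ker(Y')^*$ have the same intersection with $\e_x^\perp$. Hence
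\[
\|\hat\rho\|^2\ge\|\rho\|^2-|\rho_x|^2/Q_k(x,x),
\]
and the last term is $\lesssim1/k$ by (\ref{Pk}). Stability of $v$ gives
\[
\|\hat\rho-\rho'\|=o(1),\qquad\hat\rho_x-\rho'_x=o(n^{-1/2}),\qquad\hat u_y-u_y'=o(\sqrt n)\quad(y\sim x),
\]
because $Q'_k(x,x)\lesssim k/n$ and $\|\e_y^*G'\|\lesssim\sqrt n$. The vector $\rho'$ is independent of $x$, and its direction is left low for $H'$. So $n|\rho'_x|^2\gtrsim\|\rho'\|^2$ by (\ref{flat}). Thus for large $k$, after decreasing $c$, we may add to (\ref{ev}) the condition $|\hat\rho_x|\ge cn^{-1/2}$.

On the resulting event the first term on the right of (\ref{id}) has modulus at least $c\sqrt n/k$. By (\ref{AM}) and $|v_x|\le1$, with probability at least $c$ one of $|u_y|,|u'_y|$, $y\sim x$, is at least $c\sqrt n/k$. Exchangeability and regularity of the graph now give (\ref{goal}). $\square$

\medskip
\noindent{\it Proof of Proposition \ref{p:iso}}

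By the symmetry between $H$ and $H^*$ it is enough to take $\tilde\varphi=\varphi$. Fix $t,R>0$, write $\Pi=\Pi_K^l$, and set
\[
\mathcal D=\max\big\{|\chi(l,t\psi)-\chi(\tilde l,t\psi)|:\ l,\tilde l\in\mathrm{Ran}\,\Pi,\ \|l\|=\|\tilde l\|\le R\big\}.
\]
It suffices to prove that $\mathcal D=o(1)$. Indeed, one then passes from $t\psi$ to arbitrary low vectors as in Lemma \ref{l:iso}, by letting $K\to\infty$.

Iterating the resampling gives a stationary Markov chain $H_0,H_1,\dots$, along which $w$ and $\psi$ are constant. Let $\Pi_j=\Pi(H_j)$. We claim that
\begin{equation}\label{mix}
\lim_{j\to\infty}\limsup_{n\to\infty}\E\,\Tr\Pi_0\Pi_j=0.
\end{equation}
The transition operator $\mathcal T$ is an average over $x$ of conditional expectations, so $0\le\mathcal T\le1$ in $L^2$. Take any sequence $j=j_n\to\infty$, and let $v=(\mathcal T^j\Pi)z$ with an auxiliary standard Gaussian vector $z$. Then $\E\|v\|^2\le K$ and
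\[
\E\|v-v'\|^2=2\E\,\Tr\big(\Pi\,\mathcal T^{2j}(1-\mathcal T)\Pi\big)\le K/j.
\]
Lemma \ref{l:L}, applied to $v/\max(1,\|v\|)$, gives $\Pi v=o(1)$. By (\ref{Q}), $\|\Pi\,\mathcal T^j\Pi\|_2=o(1)$. So the bounded variable $\Tr(\Pi\,\mathcal T^j\Pi)$ is $o(1)$, and (\ref{mix}) follows.

Next, the identity $G'=G-G'\e_x(h_x'-h_x)G$ shows that $\|G'(1-\Pi^l_{k})\|_2\lesssim\|G(1-\Pi^l_{k})\|_2$ uniformly in $k$. Since $l_a'=\sigma_a'(G')^*r_a'$, left low vectors of $H'$ are left low for $H$. By induction, left low vectors of $H_j$ are left low for $H_0$ for each fixed $j$.

Fix $M$ and $j$. For $b=1,\dots,M$ let $l^b,\tilde l^b$ attain the maximum $\mathcal D(H_{bj})$, and put
\[
F_b(x)=e^{i\sqrt n\Re l_x^b}-e^{i\sqrt n\Re\tilde l_x^b},\qquad f_{xy}=\theta_{xy}(H_0)e^{it\sqrt n\Re\psi_y}.
\]
As $\theta$ is a mark, $\mathcal D(H_{bj})=|\av fF_b|+o(1)$. Let $\chi_0(l)=\av_xe^{i\sqrt n\Re l_x}$. For $a\ne b$,
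\[
\av F_a\bar F_b=\chi_0(l^a-l^b)-\chi_0(l^a-\tilde l^b)-\chi_0(\tilde l^a-l^b)+\chi_0(\tilde l^a-\tilde l^b).
\]
The four arguments are left low for $H_0$, and their squared norms differ by at most $4R^2\|\Pi_{aj}\Pi_{bj}\|$. By Lemma \ref{l:iso} for $H^*$ and (\ref{mix}), $\av F_a\bar F_b\to0$ in probability as $n\to\infty$ and then $j\to\infty$. Finally,
\[
\sum_{b=1}^M|\av fF_b|^2\le4+M\max_{a\ne b}|\av F_a\bar F_b|.
\]
By stationarity, $\limsup_n\E\mathcal D^2\le4/M$, and $M$ is arbitrary. $\square$

\medskip
To finish the proof of Theorem \ref{t:2} we use the Schoenberg--Freedman theorem \cite[Chapter 1]{K:05} in conditional form. Let $R=(R_a)_{a\ge1}$, and suppose that $(UR,\Xi)$ has the law of $(R,\Xi)$ for every unitary $U$ acting on finitely many coordinates. Then $R_a=sz_a$, where the $z_a$ are i.i.d.\ standard complex Gaussians independent of $(s,\Xi)$.

By Proposition \ref{p:iso} with $\theta=1$, every limit law in Theorem \ref{t:2} is invariant under separate rotations of the left and the right sequences. So the theorem applies to each of them conditionally on the other. Positivity and normalization of the amplitudes follow from (\ref{flat}). $\square$

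\section{Proof of Theorem \ref{t:3}}\label{s:5}
Let $\tilde H$ be an independent copy of $H$. For an edge $e=(x,y)$ put $\xi_e=\tilde H_e-H_e$, and let $H^e$ be $H$ with the entry $H_e$ replaced by $\tilde H_e$. For $\varepsilon=K/n$ define
\begin{equation}\label{marks}
\mathcal B=(H^*H+\varepsilon^2)^{-1},\qquad\nu^K_e=(\mathcal BH^*)_{yx},\qquad s_e^K=(n\mathcal B_{yy}/\Tr\mathcal B)^{1/2}.
\end{equation}

\begin{lemma}\label{l:marks}
Let $K=K_n\to\infty$, and let $e$ and $x'$ be an independent uniform edge and row. Suppose that $H_1,H_2$ differ only in the row $x'$, and that each of them has the law of $H$ given $(e,x')$. Then $\nu^K_e(H_1)-\nu_e^K(H_2)=o(1)$ and $s^K_e(H_1)-s^K_e(H_2)=o(1)$. The same holds for columns.
\end{lemma}
\textit{Proof.} By Theorem \ref{t:1}, $\Tr\mathcal B=o(n^2)$ and $\varepsilon^2\Tr\mathcal B\to\infty$ in probability. By interlacing, $\varepsilon^2|\Tr\mathcal B_1-\Tr\mathcal B_2|\le1$. The numbers $\nu_e^K$ and $i\varepsilon\mathcal B_{yy}$ are entries of
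\[
\mathcal G=\begin{pmatrix}-i\varepsilon&H\\H^*&-i\varepsilon\end{pmatrix}^{-1},\qquad\|\mathcal G\|_2^2=2\Tr\mathcal B.
\]
Hence the entries of $\mathcal G_1$ and $\mathcal G_2$ between an end of $e$ and $x'$, or a neighbour of $x'$, are $\lesssim(\Tr\mathcal B_1)^{1/2}/n$. By the resolvent identity, the entries of $\mathcal G_1-\mathcal G_2$ at $e$ are $\lesssim\Tr\mathcal B_1/n^2$. This is $o(1)$, and after multiplication by $n/(\varepsilon\Tr\mathcal B_1)$ it equals $1/K$. $\square$

\medskip
Thus, for $K=K_n\to\infty$, the families $\exp\{i\Re(a\xi_e+b\nu_e^K)\}$ with $a,b\in\mathbb C$ are marks. So is $\tau_e^2$, where
\[
\tau_e(H,\tilde H)=\min\{1,|\xi_e|s_e^K(H^e)\}.
\]

\textit{Step 1: the limit of $G$ on sampled edges.} Let $e_j=(x_j,y_j)$, $j\ge1$, be independent uniform edges. The countable family
\[
n\sigma_a,\quad\sqrt n\,l_a(x_j),\quad\sqrt n\,r_a(y_j),\quad\xi_{e_j},\quad G_{y_jx_j}
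\]
is tight; for the last variable use (\ref{AM}) with $k=0$. Pass to a subsequence along which it converges in law to $\mu_a,L^j_a,R_a^j,\xi_j,g_j$. Given $(H,\tilde H)$, the data for different $j$ are independent. So Proposition \ref{p:iso} and the Schoenberg--Freedman theorem give $R^j_a=s_jz_a^j$, where $s_j>0$ and the $z_a^j$ are i.i.d.\ standard Gaussians independent of $(\mu,L,s)$.

For fixed $K$, the variables $\nu^K_{e_j}$ and $(s_{e_j}^K)^2$ converge, jointly with the above, to
\[
g_j-\sum_a\frac{R_a^j\bar L_a^j}{\mu_a}\,\frac{K^2}{\mu_a^2+K^2}\qquad\text{and}\qquad
\frac{\sum_a|R_a^j|^2(\mu_a^2+K^2)^{-1}}{\sum_a(\mu_a^2+K^2)^{-1}}.
\]
The tails of these sums are controlled by Theorem \ref{t:1}, since the singular vectors have unit norm. As $K\to\infty$, the two expressions converge in probability to
\[
\nu_j:=g_j-s_j\sum_az_a^j\bar L_a^j/\mu_a\qquad\text{and}\qquad s_j^2.
\]
The first limit uses $\sum_a|L_a^j|^2/\mu_a^2<\infty$, and the second is the weighted law of large numbers. We may therefore choose $K=K_n\to\infty$ so slowly that $(\nu^K_{e_j},s^K_{e_j})$ converge to $(\nu_j,s_j)$, jointly with all the other variables.

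Apply Proposition \ref{p:iso} again, now with the marks $\exp\{i\Re(a\xi_e+b\nu^K_e)\}$. It shows that the array $(z^j_a)$ is independent of $(\mu,L,s,\xi,\nu)$.

Fix $m$, and let $G_I=(G\e_{x_1},\dots,G\e_{x_m})$ and $\Gamma=(G_{y_ix_j})_{i,j\le m}$. By Theorem \ref{t:1} and the definition of $\nu_j$,
\begin{equation}\label{lim}
n^{-1}G_I^*G_I\Rightarrow\mathcal M^*\mathcal M,\qquad\Gamma\Rightarrow\nu+s\mathcal Z\mathcal M.
\end{equation}
Here $\mathcal M_{aj}=\bar L_a^j/\mu_a$, $\mathcal Z_{ja}=z_a^j$, and $\nu,s,\xi$ stand for diagonal $m\times m$ matrices. By (L1), $\mathcal R=(\mathcal M^*\mathcal M)^{1/2}$ is invertible. As $\mathcal M\mathcal R^{-1}$ is an isometry, $W_0=\mathcal Z\mathcal M\mathcal R^{-1}$ has i.i.d.\ standard Gaussian entries and is independent of $(\mu,L,s,\xi,\nu)$.

\textit{Step 2: a deformed Ginibre matrix appears.} Exchange the entries $e_1,\dots,e_m$ of $H$ and $\tilde H$, and mark by a hat the quantities computed from the new pair. This pair has the law of $(H,\tilde H)$ and is independent of the edges $e_j$. The matrix $\hat H^{e_j}$ differs from $H$ only at the edges $e_i$, $i\ne j$. So Lemma \ref{l:marks}, used $m-1$ times, gives
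\[
\hat\tau_{e_j}\Rightarrow t_j:=\min\{1,|\xi_j|s_j\}>0.
\]
The resolvent identity reads $G_I=\hat G_I(1+\mathrm{diag}(\xi_{e_j})\Gamma)$. By (\ref{lim}), the Gram matrix of the vectors $n^{-1/2}\hat\tau_{e_j}\hat G\e_{x_j}$, $j\le m$, converges in law to $(Y_mY_m^*)^{-1}$, where
\[
Y_m=t^{-1}(1+\xi\nu)\mathcal R^{-1}+t^{-1}\xi s\,W_0.
\]
Since $|\xi_j|s_j/t_j\ge1$, we can split a standard Gaussian matrix off the last term:
\begin{equation}\label{AW}
Y_m=A_m+W,
\end{equation}
where $W$ has i.i.d.\ standard Gaussian entries and is independent of $(A_m,\mu)$.

\textit{Step 3: the same Gram matrix in terms of the singular values.} Given $(H,\tilde H)$, the matrix
\[
\Sigma_m=\frac1{mn}\sum_{j=1}^m\tau^2_{e_j}\,G\e_{x_j}(G\e_{x_j})^*
\]
is an average of $m$ i.i.d.\ matrices with Hilbert--Schmidt norms at most $\gamma_{x_j}\|G\|_2^2/n^2$. By (\ref{gam}) and truncation, it differs from its conditional mean by a matrix whose norm tends to zero in probability as $n\to\infty$ and then $m\to\infty$. In the basis $(r_a)$ the conditional mean has the entries
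\[
\frac{\av_{(x,y)}\tau_{xy}^2\,n\,\overline{l_a(x)}\,l_b(x)}{n\sigma_a\cdot n\sigma_b}.
\]
By Lemma \ref{l:iso} for $H^*$ with the mark $\tau^2$, and by (\ref{flat}), $\av\tau_{xy}^2n|l_x|^2$ is the same up to $o(1)$ for all left low unit vectors $l$. Denote by $c_n$ its value for $l=l_1$. Then $c_n\asymp1$, because $\tau_e\gtrsim1$ and $n|l_1(x)|^2\gtrsim1$ on a uniform edge. By polarization and Theorem \ref{t:1}, the conditional mean of $\Sigma_m$ is $c_nGG^*/n^2+o(1)$ in norm.

Apply this to the new pair. The non-zero eigenvalues of $m\hat\Sigma_m$ are those of the Gram matrix of Step 2. Pass to a further subsequence along which, for every $m$, $(\hat c_n,n\hat\sigma_a)$ converge jointly with the rest to $(\hat c,\hat\mu_a)$. The law of $(\hat c,\hat\mu)$ does not depend on $m$, and $\hat\mu$ has the law of $\mu$. We obtain, for every $a$,
\begin{equation}\label{fin}
\frac1{m\,\sigma_a(Y_m)^2}-\frac{\hat c}{\hat\mu_a^2}\to0\quad\text{in probability},\qquad m\to\infty.
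\end{equation}

\textit{Step 4: conclusion.} By (\ref{fin}), $m\sigma_1(Y_m)^2$ is bounded in probability. Thus Proposition \ref{p:Gin} of the Appendix applies to (\ref{AW}). The conditional law of the ratios $\sigma_a(Y_m)/\sigma_1(Y_m)$, given $(A_m,\mu)$, converges in probability to the law of $\beta_a/\beta_1$. By (\ref{fin}), $(\mu_a/\mu_1)$ has the law of $(\beta_a/\beta_1)$. The subsequence could be extracted from any given one, so (\ref{main}) is proved.

It follows that $\varrho(\mu)=\lim_a\pi a/(2\mu_a)$ exists in $(0,\infty)$. The sequence $\varrho(\mu)\mu$ is a function of the ratios and has the law of $\beta$. Since $\hat H-H$ has rank at most $m$, we have $\mu_{a-m}\le\hat\mu_a\le\mu_{a+m}$, and so $\varrho(\hat\mu)=\varrho(\mu)$. But the ratios of $\hat\mu$ become independent of $\mu$ as $m\to\infty$, while the law of $\hat\mu$ does not depend on $m$. Hence $\varrho(\mu)$ is independent of the ratios of $\mu$. $\square$

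\section{Appendix}
\subsection{The hard edge of the deformed Ginibre ensemble}
Let $W$ be an $m\times m$ matrix with i.i.d.\ standard complex Gaussian entries, and let $a_1,\dots,a_m$ be the eigenvalues of $AA^*$. Let $u_*=u_*(A)$ be the positive solution of
\[
\sum_{j=1}^m(u_*+a_j)^{-1}=1,
\]
or $0$ if there is none. Up to scaling, this is the saddle-point equation of \cite{SS:22}. We need the following statement, in which no regularity of $A$ is assumed. It is a direct consequence of the known determinantal structure.

\begin{proposition}\label{p:Gin}
Let $m\to\infty$.
\begin{enumerate}
\item[(i)] If $A$ is deterministic and $u_*/\sqrt m\to\infty$, then $(\sqrt{u_*}\,\sigma_a(A+W))_{a\ge1}\Rightarrow(\beta_a)_{a\ge1}$.
\item[(ii)] If $A$ is random and independent of $W$, and $m\sigma_1(A+W)^2$ is bounded in probability, then $\p(u_*\ge m^{3/4})\to1$.
\end{enumerate}
\end{proposition}
\textit{Proof.} The squared singular values of $A+W$ form a determinantal process (see \cite{BP:05} and \cite[Section 5]{DF:08}). Up to conjugation, its kernel is
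\[
\frac1{2\pi i}\int_0^\infty du\oint dv\ e^{v-u}\prod_j\frac{u+a_j}{v+a_j}\cdot\frac{J_0(2\sqrt{u\xi})J_0(2\sqrt{v\eta})}{u-v},
\]
where the contour encircles the points $-a_j$ but not $u$. Put $b_j=u_*/(u_*+a_j)\le1$ and
\[
F(s)=\prod_j(1+b_j(s-1))e^{-b_j(s-1)},\qquad\Theta=\sum_jb_j^2\ge u_*^2/m.
\]
Multiply the points of the process by $u_*$, substitute $u=u_*s$, $v=u_*t$, and move the $t$-contour to the two rays $1+re^{\pm2\pi i/3}$, $r\ge0$. The pole $t=s$ is crossed for $s<1$, and its residue produces (\ref{Bes}). The rescaled kernel is thus
\[
\mathcal K(\xi,\eta)+\frac1{2\pi i}\int_0^\infty ds\int dt\ \frac{F(s)}{F(t)}\,\frac{J_0(2\sqrt{s\xi})J_0(2\sqrt{t\eta})}{s-t}.
\]
Let $\omega(r)=\min(r,r^2)$, so that $\omega(br)\ge b^2\omega(r)$ for $b\le1$. We have $\log(1+z)-z\le-c\,\omega(|z|)$ for $z>-1$. Also $\frac12\log(1-r+r^2)+\frac r2\ge c\,\omega(r)$, since the left side has derivative $(r+r^2)/(2-2r+2r^2)$. Hence on the contours
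\[
F(s)\le e^{-c\Theta\omega(|s-1|)},\qquad|F(t)|^{-1}\le e^{-c\Theta\omega(|t-1|)}.
\]
Moreover, $|s-t|\ge c(|s-1|+|t-1|)$ and $|J_0(z)|\le e^{|z|}$. So the double integral is $O(\Theta^{-1/2})$, uniformly for bounded $\xi,\eta\ge0$. This proves (i).

For (ii) we use \'Sniady's comparison theorem \cite{Sn:02}: the singular values of $A+W$ are stochastically increasing in those of $A$. If $u_*(A)<m^{3/4}$, then $u_*(tA)=m^{3/4}$ for some $t\in(0,1)$, because $u_*(0)=m$. By (i), $\sigma_1(A+W)^2$ then dominates a variable of order $m^{-3/4}\gg m^{-1}$. Under the hypothesis of (ii), the probability of this case must tend to zero. $\square$

\end{document}
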